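# Rarefaction waves in general relativity: the Einstein–Euler equations with discontinuous data and no symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the local Cauchy problem for the Einstein–Euler equations in $3+1$ dimensions when the fluid jumps across a closed surface and, at each point, the jump is one that special relativity resolves by two rarefaction waves. We assume no symmetry, analyticity, smallness, irrotationality or higher-order compatibility. The metric is $C^{1,1}$, and the solution is smooth away from seven characteristic hypersurfaces issuing from the surface. In a fixed wave gauge, it is unique among nearby entropy solutions. The proof rests on energy estimates that lose no derivatives and hold across all the fronts at once.

## 1. Introduction

In 1948, Taub [Ta] carried Riemann's theory of nonlinear sound waves into special relativity. Ten years later, Choquet-Bruhat proved local existence for self-gravitating fluids with smooth data; see [CB]. It is natural to ask whether the two theories can be joined, that is, whether the Einstein equations can be solved when the pressure or the normal velocity has an initial jump. To our knowledge, this has been done only under symmetry assumptions. We remove the symmetry in the regime of rarefaction waves.

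We consider the Einstein–Euler system
$$\mathrm{Ric}-\tfrac12Rg=T,\qquad \nabla_\mu T^{\mu\nu}=0,\qquad T^{\mu\nu}=(\rho+p)v^\mu v^\nu+pg^{\mu\nu},\tag{1.1}$$
where $v$ is a future unit timelike vector field. The pressure $p=p(\rho)$ is smooth on an open interval of positive densities, with $\rho+p>0$ and $0<c^2:=p'(\rho)<1$.

### 1.1. Review of the problem in Minkowski spacetime

For a plane flow $v=(\cosh\psi,\sinh\psi,0,0)$, define $\sigma(\rho)$ by $\sigma'=c/(\rho+p)$. The Riemann invariants $\psi\pm\sigma$ are constant along the curves of speed $\tanh(\psi\pm\operatorname{artanh}c)$. Suppose that $(\rho+p)p''+2p'(1-p')>0$, as is the case for $p=c^2\rho$. Two constant states are then joined by a back and a front centered rarefaction wave exactly when
$$\psi_r-\psi_l>|\sigma(\rho_r)-\sigma(\rho_l)|\tag{1.2}$$
and $\frac12(\sigma(\rho_l)+\sigma(\rho_r)+\psi_l-\psi_r)$ lies in the range of $\sigma$. The second condition excludes vacuum, and it always holds for $p=c^2\rho$. The solution is a continuous function of $x/t$. Its gradient has size $1/t$ in the two fans and jumps at their four edges.

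### 1.2. Prior results

Discontinuous solutions of the Cauchy problem for (1.1) were constructed by Groah and Temple [GT] in spherical symmetry, and by Barnes, LeFloch, Schmidt and Stewart [BLSS] and LeFloch and Rendall [LR] in Gowdy symmetry. These works use one-dimensional methods. Without symmetry, there are results on bodies with a material boundary [AOS, MS] and on impulsive gravitational waves in vacuum [LuR]. In those problems the singularity is transported, and no centered wave appears.

Without gravity, Majda [Ma] posed the construction of multi-dimensional rarefaction waves as an open problem. Harabetian [Ha] treated piecewise analytic data. Alinhac [Al] constructed a single wave for general systems by a Nash–Moser scheme, under high-order compatibility conditions that suppress the other families. Continuous solutions with a jump in the gradient were studied by Métivier [Me] and Sablé-Tougeron [ST].

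The closest work is that of Luo and Yu [LY1, LY2]. They proved estimates without loss of derivatives and solved the two-rarefaction problem for two-dimensional irrotational gas dynamics near plane data. Jia and Luo have since treated vorticity, mixed wave patterns and vacuum [JL1, JL2]; see also [HH]. None of these papers includes gravity.

### 1.3. The main result

#### 1.3.1. The setting

Let $\Sigma$ be a closed 3-manifold and $S\subset\Sigma$ a closed two-sided surface. The data are a metric $\gamma$, a second fundamental form $K$, and the density and velocity of the fluid. We make three assumptions.

* **(D1)** The data are smooth up to $S$ from each side, $\gamma\in C^1(\Sigma)$ and $K\in C^0(\Sigma)$.
* **(D2)** The constraint equations hold on $\Sigma\setminus S$.
* **(D3)** At each point of $S$, the Riemann problem in the tangent Minkowski space is solved by a back and a front centered rarefaction wave, separated by one constant state. Both waves have nonzero strength and depend smoothly on the point.

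Condition (D1) excludes a mass shell on $S$. If the velocities are normal to $S$ and the pressure is as in Section 1.1, then (D3) is the condition stated there. Tangential velocities are also allowed. Examples are given in Section 7.4.

#### 1.3.2. The statement

**Main Theorem.** *Assume (D1)–(D3). There are $t^*>0$ and a solution of (1.1) on $[0,t^*]\times\Sigma$ with these data and the following properties.*

1. *The metric is $C^{1,1}$. The fluid variables are bounded, stay away from vacuum, and are locally Lipschitz for $t>0$.*
2. *The solution is $C^\infty$ away from seven smooth hypersurfaces that issue from $S$ and are disjoint for $t>0$. Two are null, one is ruled by flow lines, and four are sound fronts bounding two fans.*
3. *The gradient of the fluid variables is comparable to $1/t$ in the fans and bounded elsewhere. The solution is asymptotic at $S$ to the Riemann solutions in (D3).*
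4. *There is $\varepsilon_0>0$ with the following property. In the gauge of Section 2.2, every entropy solution with the same data, with $C^{1,1}$ metric, and within $\varepsilon_0$ of this solution in $L^\infty$, coincides with it.*

#### 1.3.3. Remarks on the theorem

**Remark 1.1.** The jump may be large and the flow may be rotational. The one-sided normal derivatives of the fluid data need not be related in any way. The metric cannot be $C^2$ up to $t=0$, since its Ricci tensor jumps at $S$.

**Remark 1.2.** We do not treat shocks, vortex sheets or vacuum. Uniqueness is proved only in a fixed gauge and among nearby solutions.

### 1.4. Comments on the proof: difficulties and ideas

In [LY2], the solution is built one region at a time, because the flow ahead of a sound front is independent of the flow behind it. Gravity travels faster than sound, so this ordering is lost. All regions between the two null hypersurfaces influence one another, and the five fluid fronts are unknown. The estimates must therefore cross free characteristic hypersurfaces on which the solution is only Lipschitz.

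We take three ideas from [LY1].

* We use fronts whose spacing is of order $t$, start at a small positive time, and prove estimates without loss that are uniform in the starting time.
* We differentiate along Cartesian directions in order to avoid top-order derivatives of the front geometry. This cannot be done repeatedly across a front. We use a single transversal derivative $q=t\partial_xU$, and we keep only the principal part of the higher Cartesian derivatives. One commutator then remains out of reach, and an explicit correction removes it; see (5.4) and (5.9).
* We absorb errors of size $1/t$ by the flux through the fronts, except for one component, which has a good sign because the fan expands. This gives uniqueness. The weight that produces the flux is needed here, since the unweighted relative entropy has the wrong sign in relativity (Remark 7.2).

Several other tools are borrowed. The principal part just mentioned is Alinhac's good unknown, and approximate solutions of high order also come from [Al]. Imposing an eikonal equation near a front, and combining conormal $L^2$ estimates with $L^\infty$ transport estimates, follow [Me, Gu]. Counting a normal derivative as two tangential ones goes back to Chen [Ch]. The relative entropy method is due to Dafermos and DiPerna; see [Da].

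### 1.5. Organization of the paper

Section 2 reduces (1.1) to a symmetric hyperbolic system. Section 3 introduces the fronts and states an existence theorem for that system, which is proved in Sections 4–6. Section 7 proves uniqueness and returns to the Einstein equations.

## 2. The reduced equations and their characteristics

### 2.1. The fluid

Let $\theta(\rho)>0$ solve $d\theta/\theta=dp/(\rho+p)$. We use the variables $w_\mu=v_\mu/\theta$, following [RS]. Since $\theta=(-g^{\mu\nu}w_\mu w_\nu)^{-1/2}$, the pair $(g,w)$ determines $(\rho,v)$. With $P^\mu=p\,g^{\mu\nu}w_\nu$, we have $T^{\mu\nu}=\partial P^\mu/\partial w_\nu$. The Euler equations become
$$A_f^\mu\nabla_\mu w=0,\qquad A^\mu_f=\partial_w^2P^\mu .\tag{2.1}$$
In the rest frame of the fluid,
$$n_\mu A_f^\mu(V,V)=\theta(\rho+p)\big[n_0(c^{-2}V_0^2+|\vec V|^2)+2V_0\,\vec n\cdot\vec V\big].$$
Thus (2.1) is symmetric hyperbolic with respect to every spacelike hypersurface. Its characteristic covectors are $n_0=\pm c|\vec n|$, each simple, and $n_0=0$, of multiplicity two.

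An *entropy solution* is a bounded weak solution, continuous in time with values in $L^2_{\rm loc}$, such that
$$\nabla_\mu(P^\mu-w_\nu T^{\mu\nu})=\nabla_\mu\big(\theta^{-1}(\rho+p)v^\mu\big)\ge0.\tag{2.2}$$
Locally Lipschitz solutions satisfy (2.2) with equality.

### 2.2. The gauge

Fix a tubular neighborhood $(-1,1)\times S\ni(x,y)$ and a smooth, time-independent, torsion-free connection $\hat\Gamma$ on $\mathbb R\times\Sigma$. Set $H^\mu=g^{\alpha\beta}(\Gamma^\mu_{\alpha\beta}-\hat\Gamma^\mu_{\alpha\beta})$. The *reduced equations* are $\nabla_\mu T^{\mu\nu}=0$ and
$$\mathrm{Ric}_{\mu\nu}-\nabla_{(\mu}H_{\nu)}=T_{\mu\nu}-\tfrac12(\operatorname{tr}T)g_{\mu\nu}.\tag{2.3}$$
In coordinates, (2.3) reads $g^{\alpha\beta}\partial_\alpha\partial_\beta g=Q(x,y,g,\partial g,w)$ with $Q$ smooth.

Choose $s_0\in(0,1)$ larger than the normal speeds of sound fronts in all the states occurring in (D3). At $t=0$ we take lapse $1$ and a smooth shift $X$ with $|X|_\gamma<1$ and $X=s_0\nu$ on $S$. Here $\nu$ is the unit normal pointing toward $x>0$. Thus $\partial_t$ is timelike, but along $S$ it outruns sound.

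The initial value of $\partial_tg$ is determined as usual by $K$ and $H=0$. By (D1), the initial values of $(g,\partial g)$ are continuous and piecewise smooth.

### 2.3. The first-order system

As in [FM], put $k_\alpha=\partial_\alpha g$ and write (2.3), with spatial indices $l,n$, as
$$\partial_tg=k_0,\qquad g^{ln}(\partial_tk_n-\partial_nk_0)=0,\qquad -g^{00}\partial_tk_0-2g^{0l}\partial_lk_0-g^{ln}\partial_lk_n=-Q.\tag{2.4}$$
This system is symmetric hyperbolic because $\partial_t$ and $dt$ are timelike.

We first work near one point of $S$. We compose the data for $(g,k,w)$, and the coefficients, with a smooth map $(x,y)\mapsto(\iota_1(x),\iota_2(y))$ from $\mathbb R\times\mathbb T^2$ into a chart. This map is the identity near the point. The function $\iota_1$ preserves signs and is constant for large $|x|$.

For $U=(G,w)$ with $G=(g,k)$, we obtain on $\mathbb R\times\mathbb T^2$ a system
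$$A^0(U)\partial_tU+A^x(U)\partial_xU+A^i(U)\partial_{y_i}U=F(x,y,U)\tag{2.5}$$
with the following properties.

* **(S1)** The matrices are symmetric and block diagonal, and $A^0>0$. The $G$-blocks depend only on $G$.
* **(S2)** The one-sided limits of the data at $x=0$ are joined by a continuous solution $U_0(\xi,y)=(G_0(y),w_0(\xi,y))$ of $(A^x-\xi A^0)\partial_\xi U_0=0$. It is independent of $\xi$ on each component of the complement of two fans, and smooth in $(\xi,y)$ on each closed fan.
* **(S3)** For $U$ near the range of $U_0$ and small $\eta\in\mathbb R^2$, the matrix $(A^0)^{-1}(A^x-\eta_iA^i)$ has six eigenvalues $\lambda_1<\dots<\lambda_6$ of constant multiplicity. The fluid block has $\lambda_2,\lambda_3,\lambda_4$. The sound speeds $\lambda_2,\lambda_4$ are simple, and $\lambda_j(U_0,0)=\xi$ in the fan of family $j=2,4$.

Here $\lambda_1,\lambda_6$ are the speeds of light. The eigenvalue $\lambda_5\equiv0$ is an artifact of (2.4), and the choice of shift separates it from the others.

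The spectral projectors $\Pi_j(U,\eta)$ are smooth. Symmetry, and differentiation of the eigenvalue equation in $\eta$, give
$$A^0\Pi_j=\Pi_j^{\mathsf T}A^0,\qquad \Pi_j(A^0)^{-1}A^i\Pi_j=-(\partial_{\eta_i}\lambda_j)\Pi_j.\tag{2.6}$$

We extend the data on $\pm x>0$ smoothly across $x=0$, and denote the resulting local smooth solutions by $U^\pm$.

## 3. Front coordinates and the existence theorem

### 3.1. The fronts and the function spaces

Let $\mu_j=\lambda_j(U_0,0)-\xi$. This function has slope $-1$ in $\xi$ outside the fans, and it has the sign of $j-i$ in the fan of family $i$. Its zero set $I_j$ is therefore the fan when $j=2,4$, and a single point outside the fans otherwise. Moreover, $I_1<\dots<I_6$.

Choose a smooth function $\xi(u,y)$ with $\partial_u\xi>0$ such that each $I_j$ corresponds to a fixed set of values of $u$, again called $I_j$. We arrange that $\xi=u$ for $|u|\ge R$, where $R$ exceeds all the $|\lambda_j|$. Let $\mathcal F$ be the set of the eight endpoints of the $I_j$.

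Let $\varpi(u)$ be smooth, vanish only on $\mathcal F$, and equal $\pm(u-u_*)$ near each $u_*\in\mathcal F$. We use the commuting vector fields
$$Z_0=t\partial_t,\qquad Z_1=\partial_{y_1},\qquad Z_2=\partial_{y_2},\qquad Z_3=\varpi\partial_u .$$
On $\{0\le t\le t^*,\ |u|\le R+2\}$ we define
$$\mathcal B=\{f:\ \partial_t^k\partial_y^\alpha Z_3^lf\in L^\infty\text{ for all }k,\alpha,l\},\qquad \mathcal A=\{f\in\mathcal B:\ \partial_uf\in\mathcal B\}.$$

Both are Fréchet algebras, stable under composition with smooth functions, and $\varpi\mathcal B\subset\mathcal A$. Their elements are smooth for $u\notin\mathcal F$. Elements of $\mathcal B$ may jump on $\mathcal F$, while those of $\mathcal A$ are Lipschitz. We call a function *flat* if its Taylor series at $t=0$ vanishes.

### 3.2. The equations in front coordinates

Take cutoffs $\chi_j(u)$ with disjoint supports in $(-R,R)$ and with $\chi_j=1$ near $I_j$. The function $\sum\chi_j\mu_j$ is piecewise smooth and vanishes on $\mathcal F$, so it equals $\varpi\beta$ for some $\beta\in\mathcal B$. Define
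$$\Lambda(u,y,U,\eta)=\sum_j\chi_j\lambda_j(U,\eta)+\Big(1-\sum_j\chi_j\Big)\xi-\varpi\beta .$$
Then $\Lambda(u,y,U_0,0)=\xi$.

We substitute $x=t\phi(t,u,y)$ and set
$$\kappa=\partial_u\phi,\qquad q=\kappa^{-1}\partial_uU=t\partial_xU,\qquad \eta=t\nabla_y\phi,\qquad B^0=A^0,\qquad B^i=tA^i .$$
The index $a$ is always summed over $0,1,2$. We determine $\phi$ by
$$\phi+Z_0\phi=\Lambda .\tag{3.1}$$
Equation (2.5) then becomes
$$\mathbf Aq+\mathbf h=0,\qquad \mathbf A=A^x-\Lambda A^0-\eta_iA^i,\qquad \mathbf h=B^aZ_aU-tF .\tag{3.2}$$

For $u$ near $I_j$ we write $\Pi=\Pi_j$. There, for all $U$ and $\eta$,
$$\Pi^{\mathsf T}\mathbf A=\mathbf A\Pi=\varpi\beta\,A^0\Pi .\tag{3.3}$$
In particular, the level sets of $u$ with $u\in I_j$ are characteristic.

Fix a cutoff $\vartheta(u)\in[0,1]$, equal to $1$ near $\mathcal F$ and supported in a small neighborhood of $\mathcal F$. On its support, the matrix $\mathbf A^+=\sum_{i\ne j}(\lambda_i-\Lambda)^{-1}\Pi_i(A^0)^{-1}$ is well defined, and
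$$\mathbf A^+\mathbf A=I-\Pi,\qquad \mathbf A\mathbf A^+=I-\Pi^{\mathsf T}.\tag{3.4}$$

### 3.3. The existence theorem

**Theorem 3.1.** *Under (S1)–(S3), there are $t^*>0$ and a solution $(U,\phi)\in\mathcal A$ of (3.1)–(3.2) such that $(U,\phi)=(U_0,\xi)$ at $t=0$, and $(U,\phi)=(U^\pm(t,tu,y),u)$ for $\pm u\ge R+1$.*

For this solution $\kappa=\partial_u\xi+O(t)$, so the change of variables is invertible for small $t>0$. Put $r=\partial_\xi U_0$. This vector vanishes outside the fans and has no $G$-component. Since $q=r+O(t)$, in the variables $(t,x,y)$ we have
$$dU=t^{-1}r\,(dx-\xi\,dt)+O(1),\qquad du=(t\,\partial_u\xi)^{-1}(dx-\xi\,dt)+O(1).\tag{3.5}$$

## 4. Preparations: approximate solutions

### 4.1. The expansion at the singularity

For any pair $(U,\phi)\in\mathcal A$ close to $(U_0,\xi)$ with $\kappa$ bounded below, let $\mathcal R=\mathbf Aq+\mathbf h\in\mathcal B$ be its residual. By (3.3),
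$$\Pi^{\mathsf T}\mathcal R=\varpi\beta A^0\Pi q+\Pi^{\mathsf T}\mathbf h\in\mathcal A\quad\text{near }I_j.\tag{4.1}$$

**Lemma 4.1.** *There is $(U^{\rm ap},\phi^{\rm ap})\in\mathcal A$, with the initial and exterior values in Theorem 3.1, whose residuals in (3.1) and (3.2) are flat.*

*Proof.* We construct series $\sum t^kU_k$ and $\sum t^k\phi_k$ with $\phi_0=\xi$. For $\pm u\ge R$ we take the Taylor coefficients of the exact solution $(U^\pm(t,tu,y),u)$.

Let $k\ge1$, and suppose that the terms of order less than $k$ leave residuals $O(t^k)$. Write $\mathcal R=t^kR_k+O(t^{k+1})$. Since $\mathbf Ar=0$ at $t=0$, the coefficient $\phi_k$ does not enter (3.2) at order $t^k$. We must solve
$$kA^0U_k+\mathbf A\,\partial_\xi U_k+(U_k\cdot\nabla_U\mathbf A)\,r=-R_k,\tag{4.2}$$
with coefficients evaluated at $U=U_0$, $\eta=0$. Once $U_k\in\mathcal A$ is known, (3.1) gives $(k+1)\phi_k\in\mathcal A$ explicitly.

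Let $e_j$ be a matrix whose columns form an $A^0$-orthonormal basis of the range of $\Pi_j$. It suffices to choose $e_j$ locally in $y$, since the solution below is unique. Write $U_k=\sum e_ja_j$ and $f_j=-e_j^{\mathsf T}R_k$. Then $f_j\in\mathcal B$, and $f_j\in\mathcal A$ near $I_j$ by (4.1).

The $j$-th component of (4.2) is
$$ka_j+\mu_j\partial_\xi a_j=f_j\tag{4.3}$$
in each of the following cases:

* outside the fans, where $r=0$;
* everywhere for $j=1,5,6$, by (S1) and $\partial_\xi G_0=0$;
* in the fan of family $j$ itself. There $\mu_j=0$ and $r=\Pi r$, and differentiating $\mathbf A\Pi=0$ in $U$ gives $\Pi^{\mathsf T}(\nabla_U\mathbf A)\Pi=0$.

We integrate each $a_j$ from $u=\pm R$ toward $I_j$. We first solve for $a_1,a_5,a_6$. We next solve for the fluid components to the right of $I_4$.

In $I_4$ we have $a_4=f_4/k$. There $(a_2,a_3)$ solves a nonsingular linear system of ordinary differential equations with coefficients in $\mathcal B$, because $\mu_2,\mu_3<0$. We integrate this system leftward across $I_4$. We treat $I_2$ and the region to its left in the same way. This supplies the incoming values for (4.3) between the fans. Wherever $\mu_j\ne0$, the equation shows that $a_j\in\mathcal A$.

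It remains to study $a_j$ as it approaches an endpoint $\xi_*$ of $I_j$ from outside. With $s=|\xi-\xi_*|$, equation (4.3) reads $ka-s\partial_sa=f$. Hence
$$a(s)=\frac{f(0)}k+C(y)s^k+s^k\int_s^{s_1}\tau^{-k-1}\big(f(\tau)-f(0)\big)\,d\tau .$$
If $k\ge2$, the last term is $O(s)$, because $f$ is Lipschitz. If $k=1$, it vanishes, because outside the fans $R_1=A^i\partial_{y_i}U_0-F(0,y,U_0)$ is locally independent of $u$.

Thus $\partial_sa=(ka-f)/s$ is bounded, and the limit $a(0)=f(0)/k$ agrees with the limit from the other side. The same formula applies to all $y$-derivatives. The identity $s\partial_sa=ka-f$ then gives $a\in\mathcal A$.

Borel's lemma, which holds for functions with values in a Fréchet space, now sums the series. On $R\le|u|\le R+1$ we join the sum to the exterior solution by a cutoff. This changes it only by a flat function. ∎

### 4.2. A forced system with smooth solutions

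Given $b=(b_1,b_2,b_3)(t,u,y)$, we consider
$$\mathbf Aq+\mathbf h=0,\qquad \phi+Z_0\phi=\Lambda+b_3,\qquad\text{where now }\ \mathbf h=B^aZ_aU-tF-b_1 .\tag{4.4}$$
Here $A^\mu$, $F$, $\Lambda$ and $\Pi$ are evaluated at $U+b_2$. The matrix $\mathbf A$ is still defined by (3.2), so (3.3) and (3.4) remain valid.

Every pair $(U',\phi')$ as in Section 4.1 produces a solution of (4.4). With all coefficients and $\mathcal R$ computed from $(U',\phi')$, set
$$b_3=\phi'+Z_0\phi'-\Lambda,\qquad b_2=\vartheta\int_{u_*}^u\kappa\,\mathbf A^+\mathcal R\,du',\qquad b_1=\mathcal R-\kappa^{-1}\mathbf A\partial_ub_2-B^aZ_ab_2,\tag{4.5}$$
where $u_*$ is the nearest point of $\mathcal F$. Then $(U'-b_2,\phi')$ solves (4.4). Near $\mathcal F$ we have $b_1=\Pi^{\mathsf T}\mathcal R-B^aZ_ab_2$, so $b\in\mathcal A$ by (4.1).

Applied to $(U^{\rm ap},\phi^{\rm ap})$, this gives a flat $b^{\rm ap}\in\mathcal A$, supported in $|u|\le R+1$.

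Let $j_\varepsilon$ be a standard mollifier in $u$, and put $J_\varepsilon f=(1-\vartheta)f+\vartheta\,(f*j_\varepsilon)$. The identity
$$u\partial_u(f*j_\varepsilon)=(u\partial_uf)*j_\varepsilon+f*\partial_u(uj_\varepsilon)$$
and its iterates show that $J_\varepsilon$ is bounded on $\mathcal B$ and on $\mathcal A$, uniformly in $\varepsilon$.

From now until we pass to the limit, we replace $\beta$ by $J_\varepsilon\beta$ in the definition of $\Lambda$, and we keep the notation $\beta$. Apply (4.5) to $(J_\varepsilon U^{\rm ap},J_\varepsilon\phi^{\rm ap})$. We obtain a *smooth* solution $\bar W=(\bar U,\bar\phi)$ of (4.4) with a smooth force $\bar b$. Both are bounded in $\mathcal A$, uniformly in $\varepsilon$. As $\varepsilon\to0$,
$$\bar b\to b^{\rm ap},\qquad \bar W\to(U^{\rm ap}-b_2^{\rm ap},\phi^{\rm ap})\qquad\text{uniformly}.$$
Indeed, they converge for $u\notin\mathcal F$ by dominated convergence, and they are uniformly Lipschitz.

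Let $\zeta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We shall solve (4.4) for $W=(U,\phi)$ with
$$b=\bar b-\zeta(t/\varepsilon)J_\varepsilon b^{\rm ap},\qquad W=\bar W\ \text{ for }t\le\varepsilon .\tag{4.6}$$
Then $b\to0$ uniformly. Moreover, for all $\alpha$ and $N$, uniformly in $\varepsilon$,
$$|Z^\alpha(b-\bar b)|+|Z^\alpha\partial_u(b-\bar b)|\le C_{\alpha,N}t^N.\tag{4.7}$$

For $|u|\ge R+1$ we have $b=0$ and $\Lambda=u$. Hence $\phi=u$ there, and $U=U^\pm$ by finite speed of propagation. All differences below are therefore supported in $|u|\le R+1$.

## 5. Energy estimates without loss of derivatives

In this section $W$ is a smooth solution of (4.4), (4.6). No constant depends on $\varepsilon$.

### 5.1. Weights and the bootstrap assumption

The *variables* are the components of $Z^\alpha W$, of weight $|\alpha|$, and those of $Z^\alpha q$ and $Z^\alpha\kappa$, of weight $|\alpha|+2$. The *coefficients* are $t,u,y$ and the $Z$-derivatives of $\beta$, $b$ and $\partial_ub$. We write $\Phi_k$ for any smooth function of finitely many coefficients and of variables of weight at most $k$. Since $[\partial_u,Z_3]=\varpi'\partial_u$, we have $\partial_uZ^\alpha W=\Phi_{|\alpha|+2}$.

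For any expression $z$, let $\delta z$ be its value at $(W,b)$ minus its value at $(\bar W,\bar b)$. With norms taken in $(u,y)$, define
$$E_m(t)=\sum_{\operatorname{weight}z\le m}\|\delta z\|_{L^2}+\sum_{\operatorname{weight}z\le m-4}\|\delta z\|_{L^\infty}.$$

The bootstrap assumption is
$$E_{13}(t)\le c_0 .\tag{B}$$
We take $c_0$, $t^*$ and $\varepsilon$ small. Then $\kappa$ is bounded below, and the segments joining the arguments at $W$ to those at $\bar W$ stay in a compact set where all our functions are defined.

**Proposition 5.1.** *Let $m\ge13$. Assume (B) on $[0,t_1]$, and assume that the variables of weight at most $m-5$ are bounded there by $K_0$. Then $E_m(t)\le C(m,K_0,N)\,t^N$ on $[0,t_1]$ for every $N$.*

### 5.2. The structure equations

Introduce the block row matrix $M=(\mathbf A\ \ \mathbf h)$. By (4.4),
$$M\partial_uW=0,\qquad M=\mathbf A\,(I\ \ {-q}),\qquad \mathbf A=A^x+(b_3-\phi)A^0-(Z_a\phi)B^a.\tag{5.1}$$
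Define $\pi=\vartheta\Pi q$ and
$$\mathcal P=\mathbf A\partial_u+\kappa B^aZ_a,\qquad \mathcal T_0=Z_0-t\,\partial_\eta\Lambda\cdot\nabla_y,\qquad \mathcal T=\mathcal T_0+\kappa^{-1}\beta Z_3 .$$

**Lemma 5.2.** *We have*
$$\mathcal Pq=\Phi_2,\tag{5.2}$$
$$q=\pi+\Phi_1,\qquad \mathcal T_0\kappa=\Phi_2,\qquad \mathcal T\pi=\Phi_2 .\tag{5.3}$$
*For $0\le i\le3$ there is a decomposition*
$$Z_iM=\mathbf AC_i+C_i'M+\varpi C_i'',\tag{5.4}$$
*in which $C_i$, $ZC_i$, $\partial_uC_i$, $C_i'$ and $C_i''$ are of the form $\Phi_4$.*

*Proof.* Differentiate $\mathbf Aq+\mathbf h=0$ in $u$ and use (5.1). This gives
$$0=\mathbf A\partial_uq-(Z_a\kappa)B^aq+B^aZ_a(\kappa q)+\Phi_2 .$$
The derivatives of $\kappa$ cancel, which proves (5.2).

By (3.4), $q=\Pi q-\mathbf A^+\mathbf h$ on the support of $\vartheta$. Away from $\mathcal F$ we have $q=Z_3U/Z_3\phi$. Together these give $q=\pi+\Phi_1$. The equation for $\kappa$ is the $u$-derivative of the equation for $\phi$.

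Next, multiply (5.2) by $\kappa^{-1}\Pi(A^0)^{-1}$. By (2.6) and (3.3),
$$\Pi\big(\kappa^{-1}\beta Z_3+Z_0+t(A^0)^{-1}A^i\partial_{y_i}\big)q=\Phi_2 .$$
Both $\Pi$ and $\mathbf A^+\mathbf h$ are of the form $\Phi_1$. Hence $Zq=\Pi Z(\Pi q)+\Phi_2$ and $\Pi Z(\Pi q)=Z(\Pi q)+\Phi_2$. The second identity in (2.6) now gives $\mathcal T(\Pi q)=\Phi_2$. Multiplying by $\vartheta$ completes the proof of (5.3).

Finally, by (3.4), the identity (5.4) holds with
$$C_i=\vartheta\mathbf A^+Z_iM,\qquad C_i'=-\vartheta Z_i\Pi^{\mathsf T},\qquad \varpi C_i''=\vartheta Z_i(\Pi^{\mathsf T}M)+(1-\vartheta)Z_iM .$$
The last expression is divisible by $\varpi$, because $\Pi^{\mathsf T}M=\varpi\beta A^0\Pi\,(I\ \ {-q})$ and $Z_3\varpi=\varpi\varpi'$. Apart from $t,u,y$, the matrix $C_i$ depends only on $Z^{\le2}W$, $Z^{\le1}b$ and $\varpi\beta$. Therefore $\partial_uC_i=\Phi_4$. ∎

### 5.3. The error terms

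Call an expression *admissible* if it is a sum of terms $\Phi_{m-5}$ and $\Phi_{m-5}\,z$, where $z$ is a variable of weight at most $m$.

If $|\alpha|\le m$, each monomial in $Z^\alpha\Phi_2$ has at most one factor of weight $m-4$ or more. Two such factors would require $2(m-6)>m$ derivatives. Thus a monomial is admissible whenever it has no factor of weight above $m$.

Let $d(t)$ be the sum of the sup norms of $Z^\alpha\delta b$ and $Z^\alpha\partial_u\delta b$ over $|\alpha|\le m+2$. Set
$$e=E_m+d,\qquad \mathcal I(t)=d(t)+\int_0^te(\tau)\frac{d\tau}\tau .$$
We write $O(e)$ for a function whose $L^2$ norm is at most $Ce$.

All variables of $\bar W$ are bounded, and $\delta(\Phi z)=\Phi\,\delta z+\bar z\,\delta\Phi$. The difference of an admissible expression is therefore bounded pointwise by $Cd$ plus $C$ times the differences of the variables it contains. In particular, it is $O(e)$.

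We shall prove that $E_m\le C\mathcal I$. Integrating $Z_0\delta z$ in time already gives
$$\|\delta z\|_{L^2}\le\mathcal I\qquad\text{if }z\text{ has weight at most }m-1 .\tag{5.5}$$

Let $\mathcal L$ be $\mathcal P$, $\mathcal T_0$ or $\mathcal T$. Its coefficients are symmetric and have bounded divergence in the variables $(\log t,u,y)$. The coefficient of $Z_0$ is uniformly positive. So if $Y$ vanishes near $t=0$ and for $|u|\ge R+1$, then
$$\|Y(t)\|_{L^2}\le C\int_0^t\big(\|Y\|_{L^2}+\|\mathcal LY\|_{L^2}\big)\frac{d\tau}\tau .\tag{5.6}$$

### 5.4. Top-order tangential derivatives

Let $|\alpha|=m$. The equation for $\phi$ shows that $\mathcal T_0Z^\alpha\phi$ is admissible. We subtract the same identity for $\bar W$. The term $(\delta\mathcal T_0)Z^\alpha\bar\phi$ is $O(e)$, so (5.6) gives
$$\|Z^\alpha\delta\phi\|_{L^2}\le C\mathcal I .\tag{5.7}$$

Now apply $Z^\gamma$ to $M\partial_uW=0$. For $|\gamma|=m-1$, the Leibniz rule shows that $M\partial_uZ^\gamma W$ is admissible. Using this fact, we find for $\gamma=\alpha$ that
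$$M\partial_uZ^\alpha W+\kappa B^a\big(Z_aZ^\alpha U-q\,Z_aZ^\alpha\phi\big)+\sum_i\alpha_i(Z_iM)\,\partial_uZ^{\alpha-1_i}W$$
is admissible. Here $1_i$ is the $i$-th unit multi-index, and the middle term is the top-order part of $(Z^\alpha M)\partial_uW$, computed from (5.1).

Subtract the corresponding identities for $\bar W$. The displayed derivatives of $\bar W$ are bounded, so
$$\begin{gathered}M\partial_uZ^{\alpha-1_i}\delta W=O(e),\\ M\partial_uZ^\alpha\delta W+\kappa B^a\big(Z_aZ^\alpha\delta U-q\,Z_aZ^\alpha\delta\phi\big)+\sum_i\alpha_i(Z_iM)\,\partial_uZ^{\alpha-1_i}\delta W=O(e).\end{gathered}\tag{5.8}$$

The last sum has weight $m+1$, so $E_m$ does not control it. We remove it by choosing
$$Y=Z^\alpha\delta U-q\,Z^\alpha\delta\phi+\sum_i\alpha_iC_iZ^{\alpha-1_i}\delta W .\tag{5.9}$$

By (5.1), $\mathcal P(Z^\alpha\delta U-qZ^\alpha\delta\phi)$ equals the first two terms in the second line of (5.8), minus $(\mathcal Pq)Z^\alpha\delta\phi$. This last term is $O(e)$ by (5.2).

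By (5.4), the first line of (5.8), and $\varpi\partial_u=Z_3$, we also have
$$\mathcal P\big(C_iZ^{\alpha-1_i}\delta W\big)=\mathbf AC_i\,\partial_uZ^{\alpha-1_i}\delta W+O(e)=(Z_iM)\,\partial_uZ^{\alpha-1_i}\delta W+O(e).$$

Hence $\mathcal PY=O(e)$. Since $Y=O(e)$, the estimate (5.6) gives $\|Y\|_{L^2}\le C\mathcal I$. With (5.5) and (5.7), we conclude that $\|Z^\alpha\delta U\|_{L^2}\le C\mathcal I$.

### 5.5. Transversal derivatives and pointwise bounds

Let $|\alpha|\le m-2$. By (5.3), the expressions $\mathcal T_0Z^\alpha\kappa$ and $\mathcal TZ^\alpha\pi$ are admissible, and they contain only variables of weight at most $|\alpha|+2$. Subtracting the identities for $\bar W$ and using (5.6), we obtain
$$\|Z^\alpha\delta\kappa\|_{L^2}+\|Z^\alpha\delta\pi\|_{L^2}\le C\mathcal I .$$
By $q=\pi+\Phi_1$ and (5.5), the same bound holds for $Z^\alpha\delta q$. This controls the whole $L^2$ part of $E_m$.

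The Sobolev inequality
$$\|f\|_{L^\infty}\le C\sum_{|\gamma|\le2}\big(\|\partial_y^\gamma f\|_{L^2}+\|\partial_u\partial_y^\gamma f\|_{L^2}\big)$$
now gives $\|Z^\alpha\delta W\|_{L^\infty}\le C\mathcal I$ for $|\alpha|\le m-4$.

For $|\alpha|\le m-6$, the functions $\mathcal T_0Z^\alpha\delta\kappa$ and $\mathcal TZ^\alpha\delta\pi$ are bounded pointwise by $Ce$, since only differences of weight at most $m-4$ occur. Integrating along the integral curves of $\mathcal T_0$ and $\mathcal T$ bounds $Z^\alpha\delta\kappa$ and $Z^\alpha\delta\pi$ in $L^\infty$ by $C\mathcal I$. The identity $q=\pi+\Phi_1$ gives the same bound for $Z^\alpha\delta q$.

### 5.6. Conclusion of the estimates

We have shown that $E_m\le C\mathcal I$. Let $X(t)=\int_0^tE_m\,d\tau/\tau$. By (4.7),
$$tX'=E_m\le CX+C_Nt^N,$$
where $C$ is independent of $N$. Moreover, $X=0$ near $t=0$. For $N>C$, integrating $(t^{-C}X)'$ gives $X\le C_Nt^N/(N-C)$. This proves Proposition 5.1. ∎

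## 6. Closing the bootstrap argument

### 6.1. Solving the forced system

In the variables $(t,x,y)$, the system (4.4) for the unknowns $(U,u)$ is
$$A^\mu\partial_\mu U+b_3A^0\partial_xU=F+t^{-1}b_1,\qquad \partial_tu+(\Lambda+b_3)\partial_xu=0,$$
with $\eta=-\nabla_yu/\partial_xu$. The first equation contains no derivative of $u$. The second is scalar and contains no derivative of $U$. One differentiation therefore gives a quasilinear symmetric hyperbolic system for $(U,u)$ and their spatial gradients.

For fixed $\varepsilon$ and $t\ge\varepsilon$, its coefficients are smooth, and we seek a compactly supported perturbation of a known smooth solution. We use the classical theorem for such systems [Ma, Chapter 2]: a smooth local solution exists, and it continues as long as its values stay in a compact subset of the state space and its first derivatives stay bounded. Thus it suffices to maintain (B) and to bound the second spatial derivatives of $W$.

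Under (B), the variables of weight at most $9$ are bounded. Proposition 5.1 with $m=13$ gives $E_{13}\le Ct$. This improves (B) on an interval $[0,t^*]$ independent of $\varepsilon$.

The only second derivative not yet bounded is $\partial_u^2W$. Differentiate (5.3) in $u$. The difference $\partial_uq-\partial_u\pi$ is bounded, and
$$|\mathcal T_0\partial_u\kappa|+|\mathcal T\partial_u\pi|\le C_\varepsilon\big(1+|\partial_u\kappa|+|\partial_u\pi|\big).$$
Gronwall's inequality on $[\varepsilon,t^*]$ bounds $\partial_u^2W$ by a constant depending on $\varepsilon$. Hence the smooth solution exists on $[0,t^*]$.

A bound for $E_{m-1}$ supplies the hypothesis of Proposition 5.1 at order $m$. By induction, $E_m\le C_{m,N}t^N$ on the same interval for all $m$ and $N$, uniformly in $\varepsilon$.

### 6.2. Proof of Theorem 3.1

The solutions just constructed are bounded in $\mathcal A$. Along a sequence $\varepsilon\to0$, they and their $Z$-derivatives converge uniformly, and their $u$-derivatives converge weakly-$*$ in $L^\infty$. Also $b\to0$ and $\varpi J_\varepsilon\beta\to\varpi\beta$ uniformly.

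The equation $M\partial_uW=0$ is linear in $\partial_uW$, so the limit solves (3.1)–(3.2). It belongs to $\mathcal A$, and it differs from $(U^{\rm ap},\phi^{\rm ap})$ by a flat function supported in $|u|\le R+1$. ∎

## 7. The flux estimate and the proof of the Main Theorem

By (3.5), $G$ is Lipschitz up to $t=0$. By (2.4), $\partial_t(k_l-\partial_lg)=0$. Over the set where the map $\iota$ of Section 2.3 is the identity, we therefore have $k=\partial g$. So Theorem 3.1 gives a solution of the reduced equations, with $g\in C^{1,1}$, near each point of $S$.

### 7.1. Uniqueness

We now denote one of these local solutions by $(\bar g,\bar w)$. Let $\mathcal C=\{|(x,y)-z_0|\le r_0-Lt,\ 0\le t\le t^*\}$ be a truncated cone in its domain. We take $L$ so large that the lateral boundary is spacelike for all metrics near $\bar g$.

**Proposition 7.1.** *There is $\varepsilon_0>0$ with the following property. Let $(g,w)$ be an entropy solution of the reduced equations in $\mathcal C$, with $g\in C^{1,1}$ and the same data as $(\bar g,\bar w)$. If $|g-\bar g|+|w-\bar w|\le\varepsilon_0$, then $(g,w)=(\bar g,\bar w)$.*

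*Proof.* Put $V=w-\bar w$ and $\dot g=g-\bar g$. Using the metric $g$ throughout, define
$$J^\mu=V_\nu T^{\mu\nu}(w)-P^\mu(w)+P^\mu(\bar w)=\tfrac12A_f^\mu(V,V)+O(|V|^3).$$
We have $\nabla_\mu P^\mu(\bar w)=T^{\mu\nu}(\bar w)\nabla_\mu\bar w_\nu$. With (2.2) and $\nabla_\mu T^{\mu\nu}(w)=0$, this gives, for $t>0$,
$$\nabla_\mu J^\mu\le-\nabla_\mu\bar w_\nu\,\big(T^{\mu\nu}(w)-T^{\mu\nu}(\bar w)\big).\tag{7.1}$$

Expand the right side in $V$. The linear term is $-V\cdot A_f^\mu(\bar w,g)\nabla_\mu\bar w$. It would vanish if $g$ were $\bar g$, so it is $O\big(|V|(|\partial\dot g|+t^{-1}|\dot g|)\big)$.

By (3.5), the remaining terms are $O(|V|^2)$ outside the fans. In the fans they equal
$$-\tfrac1{2t}\mathbf N(V,V)+O\big((1+\varepsilon_0/t)|V|^2\big).$$
Here $\mathbf A_0=A_f^x-\xi A_f^0$ and $\mathbf N=r\cdot\nabla_w\mathbf A_0$ are evaluated at $U_0$.

Differentiate $\mathbf A_0r=0$ in $\xi$ and pair the result with $r$. We obtain
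$$\mathbf N(r,r)=A_f^0(r,r)>0 .\tag{7.2}$$
This is the good sign produced by the expansion.

For the other components we use a weight. Let $\varrho=e^{B\varsigma(u)}$, where $\varsigma'=1$ on $I_4$, $\varsigma'=-1$ on $I_2$, and $\varsigma'=0$ elsewhere. The eigenvalues $\lambda_2,\lambda_4$ are the extreme ones of the fluid block. Hence, in both fans, $\varsigma'\mathbf A_0\le0$ with kernel $\mathbb Rr$. By (7.2) and compactness, we can fix $B$ so large that
$$B(\partial_u\xi)^{-1}\varsigma'\mathbf A_0-\mathbf N\le-c_1I\qquad\text{in the fans},$$
for some $c_1>0$.

By (3.5), the quadratic terms of size $1/t$ in the resulting bound for $\nabla_\mu(\varrho J^\mu)$ are at most $\frac{\varrho}{2t}(-c_1+C_B\varepsilon_0)|V|^2$, and they occur only in the fans. For small $\varepsilon_0$ we may discard them. Thus
$$\nabla_\mu(\varrho J^\mu)\le C|V|\big(|V|+|\partial\dot g|+t^{-1}|\dot g|\big).\tag{7.3}$$
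Since $\bar g\in C^{1,1}$, we also have
$$|g^{\alpha\beta}\partial_\alpha\partial_\beta\dot g|\le C\big(|\dot g|+|\partial\dot g|+|V|\big).\tag{7.4}$$

Let $\mathcal E(t)$ be the supremum of $\|V\|_{L^2}^2+\|\partial\dot g\|^2_{L^2}$ over the slices of $\mathcal C$ up to time $t$. Then $\|\dot g(t)\|_{L^2}\le t\,\mathcal E(t)^{1/2}$.

Integrate (7.3) over the cone and add the standard energy inequality for (7.4). The weight $\varrho$ is bounded above and below, and the lateral fluxes are nonnegative. We obtain $\mathcal E(t)\le C\int_0^t\mathcal E$. Hence $\mathcal E=0$. ∎

**Remark 7.2.** In the rest frame of $\bar w$, the singular part of (7.1) in a fan is a negative multiple of the increment of
$$T^{11}-\bar c^2T^{00}=p-\bar c^2\rho+(\rho+p)\big((1-\bar c^2)v_1^2-\bar c^2|v_\perp|^2\big).$$
The last term has the wrong sign, and it has no Newtonian counterpart. This is why we cannot take $B=0$.

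### 7.2. Patching the local solutions

In the wedge $|x|\le(R+1)t$, each local solution equals $U_0(x/t,y)+O(t)$. Outside the wedge it equals the classical smooth solution. After decreasing $t^*$, Proposition 7.1 therefore shows that two local solutions agree in every cone contained in both domains.

Finitely many local solutions, together with the classical solution away from $S$, now define a solution of the reduced equations on $[0,t^*]\times\Sigma$. Covering this slab by cones proves (4). Away from $S$ the same proof applies with $\varrho=1$. Statements (1) and (3) follow from Theorem 3.1 and (3.5).

For $u_*\in\mathcal F\cap I_j$, the graph $x=\varphi=t\phi(t,u_*,y)$ is smooth and satisfies
$$\partial_t\varphi=\lambda_j\big(U(t,\varphi,y),\nabla_y\varphi\big).$$
These graphs also patch. Indeed, the difference $f$ of two corresponding graphs is $O(t^2)$. Near $I_j$ we have $r\cdot\nabla\lambda_j\in\{0,1\}$, so (3.5) gives
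$$|\partial_tf+a\cdot\nabla_yf|\le(t^{-1}+C)|f|$$
for a smooth bounded vector field $a$. Gronwall's inequality for $f/t$ shows that $f=0$.

The solution is smooth away from these eight graphs. It remains to remove the one belonging to $\lambda_5$. Near $I_5$ we have $\Lambda=\xi$, so $\phi=\xi$ and the graph is $x=0$. For $t>0$, all $(t,y)$-derivatives of $(g,\partial g,w)$ are locally Lipschitz near this hypersurface. It is noncharacteristic for both (2.1) and (2.3). Solving these equations for $\partial_xw$ and $\partial_x^2g$ gives smoothness by induction. This proves (2).

### 7.3. Propagation of the gauge

By (D2) and the classical theory [CB], $H=0$ outside a wedge $|x|\le Ct$.

Since $g\in C^{1,1}$, the field $H$ is Lipschitz. The contracted Bianchi identity holds in distributions, as one sees by approximating $g$ in $W^{2,p}$ with $p<\infty$. Combining it with (2.3) and $\nabla_\mu T^{\mu\nu}=0$ gives
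$$\nabla^\mu\nabla_\mu H_\nu+\mathrm{Ric}_{\nu\mu}H^\mu=0\qquad(t>0).$$

This linear wave system has Lipschitz principal coefficients and bounded lower-order coefficients. The energy of $H$ at time $t$ is therefore at most a constant times its energy at an earlier time $t_1$. The latter is $O(t_1)$, because $H$ is Lipschitz and supported in the wedge. Letting $t_1\to0$ gives $H=0$. Thus (1.1) holds, and the Main Theorem is proved. ∎

### 7.4. Examples of initial data

We finally check that data without symmetry exist. Take $p=c^2\rho$, a closed manifold $(\Sigma,\hat\gamma)$ without conformal Killing fields, and any $S$. Let $\hat J$ be a piecewise smooth vector field whose limits on $S$ are the unit normals pointing away from $S$. For a large constant $\tau$, set $2\hat\mu=\hat R+\frac23\tau^2$.

The conformal method [CB] reduces the constraints to
$$\operatorname{div}\mathbb LY=s\hat J,\qquad -8\Delta\Omega+\hat R\,\Omega+\tfrac23\tau^2\Omega^5=|\mathbb LY|^2\Omega^{-7}+2\hat\mu\,\Omega^{-3},$$
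where $\mathbb L$ is the conformal Killing operator. At $s=0$ these equations have the solution $(Y,\Omega)=(0,1)$, and the linearization there is invertible. For small $s>0$, the implicit function theorem gives a solution in $W^{2,4}\subset C^1$. Differentiating along $S$ and then solving for the normal derivatives shows that it is smooth up to $S$ from each side.

The pair $\gamma=\Omega^4\hat\gamma$, $K=\Omega^{-2}\mathbb LY+\frac\tau3\gamma$ satisfies (D1) and (D2), with energy density $\Omega^{-8}\hat\mu$ and momentum density $s\Omega^{-10}\hat J$. On the two sides of $S$, the fluid has equal densities and opposite normal velocities, directed away from $S$. Hence (1.2) holds, and so does (D3).
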